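\documentclass[leqno,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\G}{\mathbf G}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\SSS}{\mathbf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\KMW}{\mathbf K^{MW}}
\newcommand{\KM}{\mathbf K^{M}}
\newcommand{\I}{\mathbf I}
\newcommand{\GW}{\mathbf{GW}}
\newcommand{\HA}{\mathbf H^{\A^1}}
\newcommand{\SH}{\mathbf{SH}^{S^1}}
\newcommand{\St}{\mathcal A}
\newcommand{\map}{\operatorname{map}}
\newcommand{\tr}{\operatorname{tr}}

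\title{On Morel's Vanishing Conjecture for $\A^1$-Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove Morel's conjecture that the $\A^1$-homology sheaves of a smooth variety vanish in large degrees. It fails over every perfect field and at every prime, and a smooth projective variety satisfies it exactly when it contains no rational curve over the algebraic closure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\begin{quote}
\begin{center}
``You're gonna need a bigger boat.'' -- Jaws (1975).
\end{center}
\end{quote}

\section{Introduction}

A smooth complex variety of dimension $d$ has no singular homology above degree $2d$, and none above degree $d$ if it is affine. For instance, the homology of $\mathbf C^\times$ stops in degree $1$ and that of the Riemann sphere in degree $2$.

In motivic homotopy theory the role of singular homology is taken by Morel's $\A^1$-homology sheaves $\HA_i(X)$. To define them, one takes the free Nisnevich sheaf of abelian groups on $X$, makes it $\A^1$-local in the derived category, and passes to homology. These sheaves vanish for $i<0$ and satisfy a Hurewicz theorem \cite[Ch.~6]{Mor12}. Morel proposed that the topological bounds hold for them as well.

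\begin{conjecture}[{Morel \cite[Conj.~6.34]{Mor12}}]\label{conj}
Let $X$ be a smooth quasi-projective variety of dimension $d$. Then $\HA_i(X)=0$ for $i>2d$. If $X$ is affine, then $\HA_i(X)=0$ for $i>d$.
\end{conjecture}

As Morel observes, this is a strong form of the Beilinson--Soul\'e vanishing conjecture. The sheaf $\HA_0$ is understood in many cases: Morel identified it with Milnor--Witt K-theory for smash powers of $\Gm$, and Asok showed that it detects $\A^1$-connectedness of smooth proper varieties \cite{Aso13}. Much less is known in higher degrees. Two neighbouring theories behave as the conjecture suggests. Once transfers are added, the homology of $\Gm$ is concentrated in degree $0$ \cite[Thm.~4.1]{MVW}, and the cellular $\A^1$-homology of Morel and Sawant is bounded by construction \cite{MS23}. To our knowledge, Conjecture~\ref{conj} has been open even for $X=\Gm$.

We show that both halves of the conjecture fail for curves, in the first degree in which they predict vanishing.

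\begin{theorem}[Failure of the conjecture, first part]\label{thm:first}
Let $k$ be a perfect field of any characteristic. For every $j\ge 0$, the sheaves $\HA_{2j}(\Gm)$ and $\HA_{2j+1}(\PP^1)$ have a section of order $2$. In particular, $\HA_2(\Gm)\neq0$ and $\HA_3(\PP^1)\neq 0$.
\end{theorem}

This failure is not special to these curves or to the prime $2$. Call a sheaf \emph{birational} if it takes dense open immersions to isomorphisms.

\begin{theorem}[Failure of the conjecture, second part]\label{thm:second}
Let $k$ be an algebraically closed field, $\ell$ any prime, and $\mathcal X$ a motivic space over $k$, for example a smooth variety. If one of the sheaves $\HA_i(\mathcal X;\F_\ell)$ is not birational, then infinitely many of them are not birational, and hence nonzero.
\end{theorem}

This decides the conjecture for every smooth projective variety. By a rational curve we mean a nonconstant morphism from $\PP^1$.

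\begin{corollary}\label{cor:main}
Let $X$ be a smooth quasi-projective variety over a perfect field $k$.
\begin{enumerate}
\item Suppose that $X_{\bar k}$ contains a rational curve, or is a connected affine curve other than $\A^1$. Then for every prime $\ell$ there are infinitely many $i$ with $\HA_i(X)\otimes\Z_{(\ell)}\neq0$.
\item Suppose that $X$ is projective and $X_{\bar k}$ contains no rational curve. Then $\HA_i(X)=0$ for all $i>0$.
\end{enumerate}
\end{corollary}

Part (2) is the familiar easy case. Part (1) shows that the conjecture cannot be repaired by raising the bound, or by inverting any set of primes short of all of them. We prove nothing about rational coefficients, so the Beilinson--Soul\'e conjecture is not affected.

Let us explain where the unexpected classes come from. The sections of $\HA_i(X)$ over a field are the singular homology groups of a spectrum, namely the spectrum of sections of $\Sigma^\infty X_+$. Conjecture~\ref{conj} asks these spectra to resemble finite complexes. We show that after taking $\Gm$-loops they resemble Eilenberg--MacLane spectra instead, in that their homology sees arbitrarily high powers of an element of the dual Steenrod algebra. For Theorem~\ref{thm:first} this follows quickly from the relation $2\eta=0$. That argument is confined to the prime $2$, and it says nothing about a variety such as $\PP^2$, whose reduced suspension spectrum dies when $\eta$ is inverted.

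For Theorem~\ref{thm:second} we use the method by which Bertizzolo proved that Witt K-theory is effective in characteristic $2$ \cite[\S4.2]{Ber26}. He evaluates on the semi-local simplices $\hat\Delta^\bullet$. There the tower of powers of the fundamental ideal becomes constant, while on each fixed simplex it is eventually zero. We evaluate the endomorphism ring of $\Gm$ on the same simplices and find a non-nilpotent homology class. Bertizzolo's argument, carried out in every characteristic, shows that this class does not come from the bottom homotopy sheaf. It therefore raises the Postnikov filtration of every module, and so acts nilpotently on a bounded one. A second tower argument, with Milnor--Witt symbols in place of the fundamental ideal, then shows that the module is zero.

Several other ideas are borrowed. Levine showed that the positive slices of an $S^1$-spectrum are built from motives with transfers \cite{Lev10}, which is the closest precedent for the Eilenberg--MacLane behaviour found here. Lemma~\ref{lem:separated} adapts his use of symbols to control the slice filtration \cite{Lev11,Lev13}. Self-maps of $\PP^1$ parametrized by configurations of points go back to Segal \cite{Seg79}, and to Cazanave \cite{Caz12} in the motivic setting. Section~\ref{sec:Gm} is modelled on the classical study of ring spectra in which $2=0$ \cite{Wur86}. Finally, at the characteristic, the $\PP^1$-stable form of Remark~\ref{rmk:charp} is visible in the stable stems computed by Bachmann and Hopkins \cite{BH26}. We do not use their computation.

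\subsection{Outline}
Section~\ref{sec:prelim} collects what we need about $S^1$-spectra, Milnor--Witt K-theory, semi-local simplices and classical stable homotopy theory.

Section~\ref{sec:Gm} proves Theorem~\ref{thm:first}.

Section~\ref{sec:general} deduces Theorem~\ref{thm:second} and Corollary~\ref{cor:main} from the existence of one homology class, and then constructs that class.

\subsection{Conventions}
We work with $\infty$-categories. We write $\map$ for mapping spectra, $[-,-]$ for homotopy classes of maps, and $\SSS$ for the topological sphere spectrum. A \emph{function field} is a finitely generated extension of $k$. Presheaves on smooth $k$-schemes are extended to essentially smooth schemes by filtered colimits.

\section{Preliminaries}\label{sec:prelim}

\subsection{$S^1$-spectra and $\A^1$-homology}
Let $k$ be perfect. The category $\SH(k)$ consists of the presheaves of spectra on smooth $k$-schemes that are $\A^1$-invariant and satisfy Nisnevich excision. We write $\one$ for its unit and $\pi_iE$ for the Nisnevich homotopy sheaves of $E$. Both defining conditions are stable under colimits of presheaves. Hence, for a spectrum $S$ and a smooth scheme $U$,
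\begin{equation}\label{eq:sections}
(E\otimes S)(U)\simeq E(U)\otimes S .
\end{equation}
For the same reason, the localization onto $\SH(k)$ commutes with $-\otimes S$. Morel's $\A^1$-chain complex of $\mathcal X$ therefore has underlying object $\Sigma^\infty\mathcal X_+\otimes H\Z$, where $H\Z$ is the \emph{topological} Eilenberg--MacLane spectrum. For an abelian group $\Lambda$ we put
\[
\HA_i(\mathcal X;\Lambda)=\pi_i(\Sigma^\infty\mathcal X_+\otimes H\Lambda),\qquad \HA_i(\mathcal X)=\HA_i(\mathcal X;\Z).
\]

Let $\G=\Sigma^\infty(\Gm,1)$ and $T=\Sigma^\infty(\PP^1,\infty)\simeq\G[1]$. Throughout, $\Omega E$ denotes the internal hom from $\G$ to $E$. It is a direct summand of $E(\Gm\times-)$, so $\Omega$ preserves colimits. The \emph{contraction} of a sheaf $M$ is the kernel $M_{-1}$ of the restriction $M(\Gm\times-)\to M$ along the unit section, and $M_{-n}$ is its $n$-th iterate.

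\begin{theorem}[{Morel \cite{Mor04,Mor05}}]\label{thm:morel}
The homotopy sheaves define a non-degenerate t-structure on $\SH(k)$, whose heart is the category of strictly $\A^1$-invariant sheaves. Moreover:
\begin{enumerate}
\item Suspension spectra are connective, and the tensor product of an $m$-connective and an $n$-connective object is $(m+n)$-connective.
\item A strictly $\A^1$-invariant sheaf that vanishes on all function fields is zero.
\item $\pi_i(\Omega E)\cong(\pi_iE)_{-1}$. In particular, $\Omega$ is t-exact.
\end{enumerate}
\end{theorem}

By homotopy purity, a strictly $\A^1$-invariant sheaf $M$ is birational if and only if $M_{-1}=0$.

\begin{remark}\label{rmk:basechange}
The scheme $\operatorname{Spec}\bar k$ is essentially smooth over $k$. Hence $\HA_i(X_{\bar k};\Lambda)$ is the restriction of $\HA_i(X;\Lambda)$ to smooth $\bar k$-schemes; see \cite[App.~A]{Hoy15}. Our non-vanishing statements may therefore be proved over $\bar k$.
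\end{remark}

\emph{From now on $k$ is algebraically closed, unless stated otherwise.}

\subsection{Milnor--Witt K-theory and contractions}
We write $\KMW_n$, $\KM_n$, $\GW$ and $\I^n$ for the unramified sheaves of Milnor--Witt K-theory, Milnor K-theory, Grothendieck--Witt rings and powers of the fundamental ideal. They are strictly $\A^1$-invariant. Since $-1$ is a square in $k$, we have $[a^{-1}]=-[a]$, $2\I=0$ and $\GW\cong\Z\oplus\I$.

\begin{theorem}[{Morel \cite[Ch.~3]{Mor12}}]\label{thm:MW}
For $n\ge1$, symbols induce isomorphisms $\pi_0(\G^{\otimes n})\cong\KMW_n$, compatibly with products. For all $n\in\Z$, multiplication by the symbol of the coordinate of $\Gm$ gives $\KMW_{n-1}\cong(\KMW_n)_{-1}$. Moreover $\KMW_0\cong\GW$, and $\KMW_{-n}(k)=\Z/2\cdot\eta^n$ for $n\ge1$.
\end{theorem}

The main object of this paper is the endomorphism ring
\[
R=\Omega\G=\underline{\operatorname{End}}(\G)\simeq\underline{\operatorname{End}}(T)\in\SH(k).
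\]
It is connective, $\pi_0R\cong\GW$, and $\pi_0R(k)=\Z$ is generated by the identity. Every object of the form $\Omega E$ is a right $R$-module by precomposition.

\begin{theorem}[{Kato \cite{Kat82}, Orlov--Vishik--Voevodsky \cite{OVV07}, Morel; see \cite{Deg}}]\label{thm:milnorconj}
For $n\ge0$ there are exact sequences of sheaves
\[
0\to\I^{n+1}\to\I^n\to\KM_n/2\to0,\qquad 0\to\I^{n+1}\to\KMW_n\to\KM_n\to0 .
\]
\end{theorem}

Both of our tower arguments terminate because of the next lemma.

\begin{lemma}\label{lem:finite}
Let $F$ be a function field of transcendence degree $d$, and let $n>d$. Then $\I^n(F)=0$ and $\KMW_n(F)$ is divisible.
\end{lemma}

\begin{proof}
In characteristic $2$ we have $[F:F^2]=2^d$, and $\I^n(F)=0$ by \cite[Thm.~5]{Mil71}. In other characteristics, $F$ is a $C_d$-field, so every $n$-fold Pfister form is isotropic and hence hyperbolic. In both cases Theorem~\ref{thm:milnorconj} gives $\KMW_n(F)\cong\KM_n(F)$.

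For a prime $\ell$ invertible in $k$, the norm residue theorem \cite{Voe11} gives $\KM_n(F)/\ell\cong H^n(F,\mu_\ell^{\otimes n})$. This vanishes because $\operatorname{cd}_\ell F\le d$. For $\ell=\operatorname{char}k$, the group $\KM_n(F)/\ell$ embeds in the group of differential $n$-forms of $F$ \cite[Thm.~2.1]{BK86}, which is zero.
\end{proof}

Let $M$ be strictly $\A^1$-invariant. The counit $\G^{\otimes n}\otimes\Omega^nM\to M$ gives a bilinear pairing $\KMW_n\times M_{-n}\to M$. Explicitly, $[a_1]\cdots[a_n]z$ is the pullback of $z\in M(\Gm^n\times U)$ along $(a_1,\dots,a_n)$. We use the following facts from \cite[Ch.~2--5]{Mor12}. Let $F$ be a function field and $u$ the coordinate of $\PP^1_F$. For a closed point $w$ with uniformizer $\varpi$, there is a residue homomorphism
\[
\partial_w\colon M(F(u))\longrightarrow M_{-1}(F(w)).
\]
The sections of $M$ over an open subset of $\PP^1_F$ are the elements whose residues vanish at all its closed points. For $a\in\mathcal O_w^\times$, $z\in M_{-1}(F(u))$ and $z'\in M_{-1}(\mathcal O_w)$,
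\begin{equation}\label{eq:residue}
\partial_w([a]z)=-[a(w)]\,\partial_wz,\qquad \partial_w([\varpi]z')=z'(w).
\end{equation}
Finally, $M(\G_{m,F})=M(F)\oplus[u]M_{-1}(F)$ by the definition of contraction.

\subsection{Semi-local simplices}
For a function field $F$, let $\hat\Delta^m_F$ be the semi-localization of the algebraic simplex $\Delta^m_F$ at its vertices. These form a cosimplicial scheme, and we put
\[
\Phi_F(E)=\bigl|E(\hat\Delta^\bullet_F)\bigr|,\qquad E\in\SH(k).
\]
The functor $\Phi_F$ preserves colimits. The maps $\hat\Delta^m_F\to\hat\Delta^m_k$ give natural pairings
\begin{equation}\label{eq:pairing}
\Phi_F(E)\otimes\Phi_k(E')\longrightarrow\Phi_F(E\otimes E'),
\end{equation}
because geometric realization commutes with tensor products.

\begin{lemma}\label{lem:semilocal}
Let $E\in\SH(k)$ be $a$-connective and let $M$ be strictly $\A^1$-invariant.
\begin{enumerate}
\item $\Phi_F(M)$ is the chain complex of the simplicial abelian group $M(\hat\Delta^\bullet_F)$, and $M(\hat\Delta^m_F)$ embeds in $M(F(t_1,\dots,t_m))$.
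\item $\Phi_F(E)$ is $a$-connective, and $\pi_a\Phi_F(E)$ is the cokernel of $d_0-d_1\colon(\pi_aE)(\hat\Delta^1_F)\to(\pi_aE)(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The scheme $\hat\Delta^m_F$ is a semi-localization of a smooth $k$-variety. Gabber's effacement theorem \cite[\S5]{CHK97} says that, for any $E$, the homotopy groups of $E(\hat\Delta^m_F)$ inject into those of $E$ evaluated at the generic point. So evaluation at $\hat\Delta^m_F$ is t-exact. Both claims follow from the skeletal filtration.
\end{proof}

\begin{theorem}[{Levine \cite[Thm.~7.1.1]{Lev08}}]\label{thm:levine}
The spectrum $\Phi_F(E)$ is the value at $F$ of the zeroth slice of $E$. In particular, $\Phi_F(\G\otimes E)\simeq0$ for every $E\in\SH(k)$.
\end{theorem}

\begin{corollary}\label{cor:open}
If $U\subset X$ is a dense open subscheme of a smooth scheme, then $\Phi_F(\Sigma^\infty U_+)\to\Phi_F(\Sigma^\infty X_+)$ is an equivalence.
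\end{corollary}

\begin{proof}
Stratify $X\setminus U$ by smooth subschemes with trivial normal bundles. By homotopy purity, the cofiber of $\Sigma^\infty U_+\to\Sigma^\infty X_+$ is a finite extension of objects $T^{\otimes c}\otimes\Sigma^\infty Y_+$ with $c\ge1$.
\end{proof}

We also need the corresponding vanishing for motivic complexes:
\begin{equation}\label{eq:motivic}
\Phi_F(\Z/2(n))\simeq0\qquad\text{for }n\ge1 .
\end{equation}
This is the criterion of Bachmann and Fasel \cite[Ch.~7, Thm.~4.4]{BF}, applied to the effective spectrum representing mod $2$ motivic cohomology.

\subsection{The dual Steenrod algebra and the transfer}
Fix a prime $\ell$, and let $\St_*=H_*(H\F_\ell;\F_\ell)$ be the topological dual Steenrod algebra. By \cite{Mil58}, it is a polynomial ring if $\ell=2$, with $\St_1=\F_2\xi_1$. If $\ell$ is odd, then $\St_{2\ell-2}=\F_\ell\xi_1$ and $\xi_1$ is a polynomial generator. In both cases, no nonzero element of $\St_{2\ell-2}$ is nilpotent.

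If $P$ is an $a$-connective spectrum, a homomorphism $\lambda\colon\pi_aP\to\F_\ell$ determines a map $P\to\Sigma^aH\F_\ell$. We write $\lambda_*\colon H_{a+i}(P;\F_\ell)\to\St_i$ for its effect on homology.

\begin{lemma}\label{lem:mult}
Let $P\otimes P'\to P''$ be a pairing, with $P,P''$ $a$-connective and $P'$ connective. Let $\lambda,\lambda',\lambda''$ be homomorphisms from $\pi_aP$, $\pi_0P'$, $\pi_aP''$ to $\F_\ell$ such that $\lambda''(xx')=\lambda(x)\lambda'(x')$. Then $\lambda''_*(yy')=\lambda_*(y)\lambda'_*(y')$ for all homology classes $y,y'$.
\end{lemma}

\begin{proof}
The two resulting maps $P\otimes P'\to\Sigma^aH\F_\ell$ agree on $\pi_a$. They are homotopic because the source is $a$-connective.
\end{proof}

Let $C$ be a cyclic group of order $\ell$, and let $X,W$ be objects with $C$-action in a stable category. The \emph{transfer} $\tr(\gamma)$ of a non-equivariant map $\gamma\colon X\to W$ is the equivariant composite
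\[
X\longrightarrow\prod_CX\simeq\bigoplus_CX\longrightarrow W
\]
whose last map is adjoint to $\gamma$. Its underlying map is $\sum_{g\in C}g\gamma g^{-1}$. Transfers are compatible with exact functors and with composition with equivariant maps. An equivariant map that factors equivariantly through a coinduced object $\prod_CQ$ is the transfer of the component $X\to Q\to W$.

If $X=\SSS$ and $W$ is a spectrum, both with trivial action, an equivariant map is the same as a map $\Sigma^\infty BC_+\to W$. In that case $\tr(\gamma)=\gamma\circ t$, where $t\colon\Sigma^\infty BC_+\to\SSS$ is the transfer of the universal cover.

\begin{theorem}[Kahn--Priddy \cite{KP72}]\label{thm:KP}
The restriction of $t$ to the fiber of the augmentation $\Sigma^\infty BC_+\to\SSS$ is surjective onto the $\ell$-primary stable stems in positive degrees.
\end{theorem}

\section{The multiplicative group}\label{sec:Gm}

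\begin{proof}[Proof of Theorem~\ref{thm:first}]
By Remark~\ref{rmk:basechange} we may take $k$ algebraically closed. Since $T\simeq\G[1]$, it suffices to treat $\Gm$. For $n\ge1$ put
\[
B_n=\map(\G^{\otimes(n+1)},\G)=(\Omega^{n+1}\G)(k).
\]
By \eqref{eq:sections} and Theorem~\ref{thm:morel}, for every abelian group $\Lambda$,
\begin{equation}\label{eq:Bn}
H_i(B_n;\Lambda)\cong\pi_i(\G\otimes H\Lambda)_{-n-1}(k)\subset\HA_i(\Gm;\Lambda)(\Gm^{n+1}).
\end{equation}
The spectrum $B_n$ is connective. By Theorem~\ref{thm:MW}, the group $\pi_0B_n=\operatorname{Hom}(\KMW_{n+1},\KMW_1)$ has order $2$ and is generated by multiplication by $\eta^n$. Let $\lambda_n\colon\pi_0B_n\to\F_2$ be the isomorphism.

Composition gives pairings
\[
B_n\otimes B_1\longrightarrow B_{n+1},\qquad (f,g)\longmapsto f\circ(\G^{\otimes n}\otimes g).
\]
They send $\eta^n\otimes\eta$ to $\eta^{n+1}$, so Lemma~\ref{lem:mult} applies to them.

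The fiber of $B_1\to H\F_2$ is $1$-connective. Hence $H_1(B_1;\F_2)\to\St_1$ is surjective, and we can choose $y_1$ mapping to $\xi_1$. Define $y_{n+1}=y_ny_1\in H_{n+1}(B_{n+1};\F_2)$. Then $\lambda_{n*}(y_n)=\xi_1^n$ for all $n\ge1$.

Now let $n=2j+1$, and let $z\in H_{2j}(B_n;\Z)$ be the integral Bockstein of $y_n$. Then $2z=0$. The mod $2$ Bockstein $\beta$ is a derivation of $\St_*$ with $\beta\xi_1=1$. So the reduction of $z$ maps to
\[
\beta(\xi_1^{2j+1})=\xi_1^{2j}\neq0 .
\]
Thus $z$ has order $2$, and \eqref{eq:Bn} finishes the proof.
\end{proof}

\section{Arbitrary spaces}\label{sec:general}

\subsection{The proof}
Fix a prime $\ell$ and put
\[
B=\Phi_k(R),\qquad \mathcal R=R\otimes H\F_\ell .
\]
Then $B$ is a connective ring spectrum and $\pi_*\Phi_k(\mathcal R)=H_*(B;\F_\ell)$. The two ends of a section of $\GW$ over $\hat\Delta^1_k$ have the same rank, so $\pi_0B=\Z$ by Lemma~\ref{lem:semilocal}. Let $\rho\colon\pi_0B\to\F_\ell$ be the reduction map.

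We assume the following result for now, and prove it in Section~\ref{sec:class}.

\begin{theorem}\label{thm:key}
There is a class $\xi\in H_{4\ell-4}(B;\F_\ell)$ such that
\begin{enumerate}
\item $\rho_*(\xi)\in\St_*$ is not nilpotent;
\item $\xi$ lies in the image of $\pi_{4\ell-4}\Phi_k(\tau_{\ge1}\mathcal R)\to\pi_{4\ell-4}\Phi_k(\mathcal R)$.
\end{enumerate}
\end{theorem}

On a module with bounded homology, these two properties pull in opposite directions.

\begin{lemma}\label{lem:bottom}
Let $N$ be an $a$-connective right $R$-module such that $\pi_aN$ is killed by a power of $\ell$ and $N\otimes H\F_\ell$ is bounded above. Then, for every function field $F$, the map
\[
d_0-d_1\colon(\pi_aN)(\hat\Delta^1_F)\longrightarrow(\pi_aN)(F)
\]
is surjective.
\end{lemma}

\begin{proof}
Put $P=\Phi_F(N)$. By Lemma~\ref{lem:semilocal}, $P$ is $a$-connective and we must show that $\pi_aP=0$. Suppose not. Since $\pi_aP$ is killed by a power of $\ell$, there are a homomorphism $\lambda\colon\pi_aP\to\F_\ell$ and an element $x\in\pi_aP$ with $\lambda(x)=1$.

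The pairing \eqref{eq:pairing} gives a unital action $P\otimes B\to P$. Let $x_0\in H_a(P;\F_\ell)$ be the Hurewicz image of $x$, and put $x_{n+1}=x_n\xi$. As $\pi_0B=\Z$ is generated by the unit, Lemma~\ref{lem:mult} applies to $\lambda,\rho,\lambda$. It gives
\[
\lambda_*(x_n)=\rho_*(\xi)^n\neq0\qquad\text{for all }n .
\]

Now put $\mathcal N=N\otimes H\F_\ell$, so that $H_*(P;\F_\ell)=\pi_*\Phi_F(\mathcal N)$. By Theorem~\ref{thm:morel}(1), the action of $\mathcal R$ on $\mathcal N$ lifts to pairings
\[
\tau_{\ge m}\mathcal N\otimes\tau_{\ge1}\mathcal R\longrightarrow\tau_{\ge m+1}\mathcal N .
\]
We have $\mathcal N=\tau_{\ge a}\mathcal N$. By induction, \eqref{eq:pairing} and Theorem~\ref{thm:key}(2) show that $x_n$ comes from $\pi_*\Phi_F(\tau_{\ge a+n}\mathcal N)$. But $\tau_{\ge a+n}\mathcal N=0$ for large $n$, because $\mathcal N$ is bounded above. So $x_n=0$ for large $n$, a contradiction.
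\end{proof}

The next lemma turns this surjectivity into vanishing. Products with long symbols vanish by Lemma~\ref{lem:finite}, and the hypothesis lets us shorten the symbols one step at a time.

\begin{lemma}\label{lem:separated}
Let $M$ be a strictly $\A^1$-invariant sheaf killed by a power of $\ell$. Suppose that
\[
d_0-d_1\colon M_{-j}(\hat\Delta^1_F)\longrightarrow M_{-j}(F)
\]
is surjective for all $j\ge1$ and all function fields $F$. Then $M_{-1}=0$.
\end{lemma}

\begin{proof}
Fix $d\ge0$, and consider the following statement for $m\ge0$.
\begin{quote}
$(V_m)$\quad For every function field $F$ of transcendence degree $d$, every symbol $s=[a_1]\cdots[a_m]$ with $a_i\in F^\times$, and every $x\in M_{-m-1}(F)$, we have $sx=0$ in $M_{-1}(F)$.
\end{quote}
For $m>d$ it holds because $\KMW_m(F)$ is divisible and $M_{-1}$ is killed by a power of $\ell$. The statement $(V_0)$ says that $M_{-1}$ vanishes on function fields of transcendence degree $d$. Since $d$ is arbitrary, Theorem~\ref{thm:morel}(2) reduces us to showing that $(V_{m+1})$ implies $(V_m)$.

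Let $F$, $s$ and $x$ be as in $(V_m)$. Choose a coordinate $u$ on $\PP^1_F$ that identifies $\hat\Delta^1_F$ with the semi-localization at $0$ and $\infty$. By hypothesis, $x=\alpha(0)-\alpha(\infty)$ for some $\alpha\in M_{-m-1}(\hat\Delta^1_F)$. Put
\[
z=s\alpha\in M_{-1}(\hat\Delta^1_F),\qquad b=[u]z\in M(F(u)).
\]
Let $w$ be a closed point of $\G_{m,F}$. By \eqref{eq:residue},
\[
\partial_wb=\pm[u(w)][a_1]\cdots[a_m]\,\partial_w\alpha,\qquad \partial_w\alpha\in M_{-m-2}(F(w)).
\]
The field $F(w)$ is finite over $F$, so this residue vanishes by $(V_{m+1})$. Hence $b\in M(\G_{m,F})$, and we can write $b=c+[u]y$ with $c\in M(F)$ and $y\in M_{-1}(F)$.

It follows that $[u](z-y)=c$ has zero residue at $0$ and at $\infty$. At $0$, the second formula of \eqref{eq:residue} gives $z(0)=y$. At $\infty$, the same formula together with $[u]=-[u^{-1}]$ gives $z(\infty)=y$. Therefore $sx=z(0)-z(\infty)=0$.
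\end{proof}

We can now prove a statement that contains Theorem~\ref{thm:second}.

\begin{theorem}\label{thm:spectra}
Let $E\in\SH(k)$ be bounded below. If $\Omega E\otimes H\F_\ell$ is bounded above, then multiplication by $\ell$ is an equivalence on $\Omega E$.
\end{theorem}

\begin{proof}
Let $E'$ be the cofiber of multiplication by $\ell$ on $E$. We must show that $\Omega E'=0$. Note that $E'$ is bounded below, its homotopy sheaves are killed by $\ell^2$, and $\Omega E'\otimes H\F_\ell$ is bounded above.

Suppose that $\Omega E'\neq0$. Let $a$ be the least integer with $\pi_a(\Omega E')\neq0$, and put $M=\pi_aE'$, so that $M_{-1}\neq0$. For $j\ge1$, the object $N=\Omega^jE'$ is a right $R$-module. Since $\Omega$ is t-exact and preserves colimits, $N$ is $a$-connective, $\pi_aN=M_{-j}$, and $N\otimes H\F_\ell$ is bounded above. Lemma~\ref{lem:bottom} now gives the hypothesis of Lemma~\ref{lem:separated}. Hence $M_{-1}=0$, a contradiction.
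\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Take $E=\Sigma^\infty\mathcal X_+$. The homotopy sheaves of $\Omega E\otimes H\F_\ell$ are the contractions $\HA_i(\mathcal X;\F_\ell)_{-1}$. If only finitely many are nonzero, then $\ell$ is invertible on $\Omega E$ by Theorem~\ref{thm:spectra}. In that case $\Omega E\otimes H\F_\ell=0$, and all the contractions vanish.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We start with (2), so here $k$ is only assumed perfect. The scheme of nonconstant maps $\PP^1\to X$ is locally of finite type and has no $\bar k$-point. So $X$ has no rational curve over any extension of $k$. If $U$ is smooth and connected with function field $F$, it follows that $X(F)=X(F(t))$, and $X(U)=X(F)$ by \cite[Prop.~6.2]{GLL15}. Consider the presheaf of spectra
\[
D(U)=\prod_{U_i}\Sigma^\infty X(U_i)_+,
\]
where $U_i$ runs over the connected components of $U$. It is $\A^1$-invariant and inverts dense open immersions.

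The presheaf $D$ also satisfies Nisnevich excision. Indeed, in a distinguished square over a connected base, either both open immersions are dense or the \'etale map is an isomorphism. Since $D$ agrees with $U\mapsto\Sigma^\infty X(U)_+$ on connected schemes, we get $D\simeq\Sigma^\infty X_+$ in $\SH(k)$. The values of $D$ are sums of spheres, so $\HA_i(X)=0$ for $i>0$. We also see that $\Omega\Sigma^\infty X_+=0$.

For (1), we may assume $k$ algebraically closed by Remark~\ref{rmk:basechange}. Put $E=\Sigma^\infty X_+$. It suffices to find a nonzero homomorphism from some homotopy group of $(\Omega E)(k)$ to $\Z$. For then no prime $\ell$ is invertible on $\Omega E$, so $\HA_i(X;\F_\ell)\neq0$ for infinitely many $i$ by Theorem~\ref{thm:spectra}. The claim follows from the exact sequences
\[
0\to\HA_i(X)/\ell\to\HA_i(X;\F_\ell)\to\HA_{i-1}(X)[\ell]\to0 .
\]

Suppose first that $X$ contains a rational curve. An ample line bundle is a class in $H^1(X,\mathcal O^\times)$, and so gives a map $E\to\mathcal O^\times[1]$. We obtain a homomorphism
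\[
\pi_1\bigl((\Omega E)(k)\bigr)=[T,E]\longrightarrow[T,\mathcal O^\times[1]]=\operatorname{Pic}(\PP^1)=\Z .
\]
It sends the class of the rational curve to its degree, which is not zero.

Suppose next that $X$ is an affine curve, obtained by removing $r\ge1$ points from a smooth projective curve $\bar X$. Homotopy purity gives a cofiber sequence $E\to\Sigma^\infty\bar X_+\to T^{\oplus r}$. If $\bar X$ has positive genus, then $\Omega\Sigma^\infty\bar X_+=0$ by the proof of (2), so $\Omega E\simeq R^{\oplus r}$. If $\bar X=\PP^1$, then $r\ge2$ and $E\simeq\one\oplus\G^{\oplus(r-1)}$. In both cases $R$ is a summand of $\Omega E$, and $\pi_0R(k)=\Z$.
\end{proof}

\subsection{Construction of the class}\label{sec:class}
We now prove Theorem~\ref{thm:key}. Its two parts come from Propositions~\ref{prop:transfer} and~\ref{prop:GW} respectively.

\begin{proposition}\label{prop:transfer}
The unit $\SSS\to B$ is zero on the $\ell$-primary stable stems in positive degrees.
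\end{proposition}

\begin{proof}
Let $C$ be cyclic of order $\ell$, and let it act on $V=\A^\ell$ by permuting coordinates $z_g$ indexed by $g\in C$. The monic polynomial
\[
f(x)=\prod_{g\in C}(x-z_g)
\]
defines a $C$-invariant morphism $V\times\PP^1\to\PP^1$ sending $V\times\{\infty\}$ to $\infty$. By adjunction we get an equivariant map
\[
\varphi\colon\Sigma^\infty V_+\longrightarrow\underline{\operatorname{End}}(T)=R,
\]
where $C$ acts trivially on $R$. We compute it in two ways.

First, the origin is a fixed point of $V$, and its inclusion is an equivariant equivalence $\one\to\Sigma^\infty V_+$. Over the origin, $f$ is the map $x\mapsto x^\ell$ with the trivial equivariant structure. This map has class $\ell$ in $[T,T]=\Z$, as one sees on $\operatorname{Pic}(\PP^1)$. So $\varphi$ is equivariantly homotopic to the composite
\[
\Sigma^\infty V_+\longrightarrow\one\xrightarrow{\ \ell\ }R,
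\]
where the second map has the trivial equivariant structure.

Second, let $U\subset V$ be the open subset on which the $z_g$ are pairwise distinct. The zero locus $Z$ of $f$ in $U\times\PP^1$ is the disjoint union of the graphs $Z_g=\{x=z_g\}$. For a closed subset $Y\subset U\times\PP^1$, let $Q_Y$ be the suspension spectrum of $(U\times\PP^1)/(U\times\PP^1\setminus Y)$. Over $U$, the map $f$ factors equivariantly as
\[
\Sigma^\infty U_+\otimes T\longrightarrow Q_Z\longrightarrow\Sigma^\infty\bigl(\PP^1/(\PP^1\setminus\{0\})\bigr)\simeq T .
\]
Since the $Z_g$ are disjoint, $Q_Z\to\prod_gQ_{Z_g}$ is an equivalence by Mayer--Vietoris. The group $C$ permutes the factors freely, so $Q_Z$ is coinduced. Hence $\varphi|_U=\tr(\gamma)$ for some map $\gamma\colon\Sigma^\infty U_+\to R$.

We now apply $\Phi_k$. By Corollary~\ref{cor:open} and $\A^1$-invariance, the equivariant map $\Phi_k(\Sigma^\infty U_+)\to\Phi_k(\one)$ is an equivalence. So the unit of $\Phi_k(\one)$ lifts to an equivariant map $\iota\colon\SSS\to\Phi_k(\Sigma^\infty U_+)$. Put $e=\Phi_k(\gamma)\circ\iota\in\pi_0B=\Z$.

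Our two descriptions of $\Phi_k(\varphi|_U)\circ\iota$ show that the composites
\[
\Sigma^\infty BC_+\xrightarrow{\ \mathrm{aug}\ }\SSS\xrightarrow{\ \ell\ }B
\qquad\text{and}\qquad
\Sigma^\infty BC_+\xrightarrow{\ t\ }\SSS\xrightarrow{\ e\ }B
\]
are homotopic. Restricting to the base point gives $\ell=\ell e$, so $e$ is the unit. Thus the unit of $B$ kills the restriction of $t$ to the fiber of the augmentation. We conclude by Theorem~\ref{thm:KP}.
\end{proof}

The next proposition is Bertizzolo's argument. In characteristic $2$, the vanishing of $\Phi_k(\I)$ that it contains is his result \cite[\S4.2]{Ber26}.

\begin{proposition}\label{prop:GW}
We have $\pi_i\Phi_k(\pi_0\mathcal R)=0$ for all $i\ge3$.
\end{proposition}

\begin{proof}
The sheaf $\pi_0\mathcal R$ is the cokernel of multiplication by $\ell$ on $\GW\cong\Z\oplus\I$. Since $2\I=0$, it is the constant sheaf $\F_\ell$ if $\ell$ is odd, and $\F_2\oplus\I$ if $\ell=2$. The functor $\Phi_k$ takes a constant sheaf to a discrete spectrum. So we only have to consider $\Phi_k(\I)$.

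We first compute $\Phi_k(\KM_n/2)$ for $n\ge1$. In characteristic $2$, the theorem of Geisser and Levine \cite{GL00} gives $\KM_n/2\simeq\Z/2(n)[n]$. Hence $\Phi_k(\KM_n/2)=0$ by \eqref{eq:motivic}. In other characteristics, the norm residue theorem gives a cofiber sequence
\[
\Z/2(n-1)[n]\longrightarrow\Z/2(n)[n]\longrightarrow\KM_n/2 ;
\]
see \cite[Lemma~2.4]{OVV07}. By \eqref{eq:motivic}, $\Phi_k(\KM_n/2)$ is then zero for $n\ge2$, and is $\F_2[2]$ for $n=1$.

In every characteristic, Theorem~\ref{thm:milnorconj} now shows that the maps
\[
\Phi_k(\I^2)\longleftarrow\Phi_k(\I^3)\longleftarrow\Phi_k(\I^4)\longleftarrow\cdots
\]
are equivalences. On the other hand, $\I^n(\hat\Delta^m_k)$ embeds in $\I^n(k(t_1,\dots,t_m))$ by Lemma~\ref{lem:semilocal}. This group is zero for $m<n$ by Lemma~\ref{lem:finite}, so $\Phi_k(\I^n)$ is $n$-connective. Therefore $\Phi_k(\I^2)=0$. It follows that $\Phi_k(\I)\simeq\Phi_k(\KM_1/2)$, which has no homotopy above degree $2$.
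\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Let $\alpha\in\pi_{2\ell-3}\SSS$ be the first element of order $\ell$ in positive degree. It is detected by the Steenrod operation $P^1$, which we read as $Sq^2$ if $\ell=2$. By Proposition~\ref{prop:transfer}, the unit of $B$ extends to a map
\[
\SSS\cup_\alpha e^{2\ell-2}\longrightarrow B .
\]
Let $\zeta\in H_{2\ell-2}(B;\F_\ell)$ be the image of the top cell. The class in $H^0(B;\F_\ell)$ defined by $\rho$ restricts to the generator of the bottom cell, on which $P^1$ acts nontrivially. So $\rho_*(\zeta)\in\St_{2\ell-2}$ pairs nontrivially with $P^1$. It is therefore nonzero, and hence not nilpotent.

Put $\xi=\zeta^2$. By Lemma~\ref{lem:mult}, $\rho_*(\xi)=\rho_*(\zeta)^2$, which proves (1). For (2), consider the exact sequence
\[
\pi_{4\ell-4}\Phi_k(\tau_{\ge1}\mathcal R)\longrightarrow\pi_{4\ell-4}\Phi_k(\mathcal R)\longrightarrow\pi_{4\ell-4}\Phi_k(\pi_0\mathcal R).
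\]
Since $4\ell-4\ge4$, the last group vanishes by Proposition~\ref{prop:GW}.
\end{proof}

\begin{remark}\label{rmk:charp}
When $\ell=p$ is the characteristic of $k$, we can also name degrees in which classes appear. Identify $C$ with $\F_p$. The configuration space $U$ then contains the $C$-stable affine line $\{(z+g)_{g\in\F_p}\}$. Restricting to this line, the proof of Proposition~\ref{prop:transfer} works with $\Phi_k$ replaced by evaluation at $k$. So the class $\zeta$ already exists in $H_{2p-2}(R(k);\F_p)$, and its powers show that
\[
\HA_{2i(p-1)}(\Gm;\F_p)_{-1}(k)\neq0\qquad\text{for all }i\ge0 .
\]
\end{remark}

\begin{thebibliography}{MVW06}

\bibitem[Aso13]{Aso13} A.~Asok, \emph{Birational invariants and $\A^1$-connectedness}, J. Reine Angew. Math. \textbf{681} (2013), 39--64.

\bibitem[BCD+]{BF} T.~Bachmann, B.~Calm\`es, F.~D\'eglise, J.~Fasel and P.~A.~{\O}stv{\ae}r, \emph{Milnor--Witt motives}, Mem. Amer. Math. Soc.; arXiv:2004.06634.

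\bibitem[BH26]{BH26} T.~Bachmann and M.~J.~Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces at the characteristic}, arXiv:2611.02320.

\bibitem[Ber26]{Ber26} G.~Bertizzolo, \emph{On the Morel structure conjecture}, arXiv:2607.08905.

\bibitem[BK86]{BK86} S.~Bloch and K.~Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES \textbf{63} (1986), 107--152.

\bibitem[Caz12]{Caz12} C.~Cazanave, \emph{Algebraic homotopy classes of rational functions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012), 511--534.

\bibitem[CHK97]{CHK97} J.-L.~Colliot-Th\'el\`ene, R.~Hoobler and B.~Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Fields Inst. Commun. \textbf{16} (1997), 31--94.

\bibitem[D\'eg]{Deg} F.~D\'eglise, \emph{Notes on Milnor--Witt K-theory}, arXiv:2305.18609.

\bibitem[GLL15]{GLL15} O.~Gabber, Q.~Liu and D.~Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. \textbf{164} (2015), 1187--1270.

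\bibitem[GL00]{GL00} T.~Geisser and M.~Levine, \emph{The K-theory of fields in characteristic $p$}, Invent. Math. \textbf{139} (2000), 459--493.

\bibitem[Hoy15]{Hoy15} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. \textbf{702} (2015), 173--226.

\bibitem[KP72]{KP72} D.~S.~Kahn and S.~B.~Priddy, \emph{Applications of the transfer to stable homotopy theory}, Bull. Amer. Math. Soc. \textbf{78} (1972), 981--987.

\bibitem[Kat82]{Kat82} K.~Kato, \emph{Symmetric bilinear forms, quadratic forms and Milnor K-theory in characteristic two}, Invent. Math. \textbf{66} (1982), 493--510.

\bibitem[Lev08]{Lev08} M.~Levine, \emph{The homotopy coniveau tower}, J. Topol. \textbf{1} (2008), 217--267.

\bibitem[Lev10]{Lev10} M.~Levine, \emph{Slices and transfers}, Doc. Math., Extra Vol. Suslin (2010), 393--443.

\bibitem[Lev11]{Lev11} M.~Levine, \emph{The slice filtration and Grothendieck--Witt groups}, Pure Appl. Math. Q. \textbf{7} (2011), 1543--1584.

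\bibitem[Lev13]{Lev13} M.~Levine, \emph{Convergence of Voevodsky's slice tower}, Doc. Math. \textbf{18} (2013), 907--941.

\bibitem[MVW06]{MVW} C.~Mazza, V.~Voevodsky and C.~Weibel, \emph{Lecture notes on motivic cohomology}, Clay Math. Monogr. \textbf{2}, Amer. Math. Soc., 2006.

\bibitem[Mil58]{Mil58} J.~Milnor, \emph{The Steenrod algebra and its dual}, Ann. of Math. \textbf{67} (1958), 150--171.

\bibitem[Mil71]{Mil71} J.~Milnor, \emph{Symmetric inner products in characteristic $2$}, in Prospects in Mathematics, Ann. of Math. Stud. \textbf{70} (1971), 59--75.

\bibitem[Mor04]{Mor04} F.~Morel, \emph{An introduction to $\A^1$-homotopy theory}, ICTP Lect. Notes \textbf{15} (2004), 357--441.

\bibitem[Mor05]{Mor05} F.~Morel, \emph{The stable $\A^1$-connectivity theorems}, K-Theory \textbf{35} (2005), 1--68.

\bibitem[Mor12]{Mor12} F.~Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. \textbf{2052}, Springer, 2012.

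\bibitem[MS23]{MS23} F.~Morel and A.~Sawant, \emph{Cellular $\A^1$-homology and the motivic version of Matsumoto's theorem}, Adv. Math. \textbf{434} (2023), 109346.

\bibitem[OVV07]{OVV07} D.~Orlov, A.~Vishik and V.~Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. \textbf{165} (2007), 1--13.

\bibitem[Seg79]{Seg79} G.~Segal, \emph{The topology of spaces of rational functions}, Acta Math. \textbf{143} (1979), 39--72.

\bibitem[Voe11]{Voe11} V.~Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. \textbf{174} (2011), 401--438.

\bibitem[W\"ur86]{Wur86} U.~W\"urgler, \emph{Commutative ring-spectra of characteristic $2$}, Comment. Math. Helv. \textbf{61} (1986), 33--45.

\end{thebibliography}

\end{document}
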